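\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fm}{{\mathfrak m}}

\begin{document}
\title{Rational Curves That Cannot All Be Real}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A question of Fulton asks for the possible number of real solutions to an
enumerative problem whose conditions are imposed by general real figures.
All solutions may be real for Schubert problems on Grassmannians, for
conics meeting linear spaces, and for parameterized rational curves in a
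Grassmannian subject to simple conditions.
We show that this fails for unparameterized rational curves, already in a
product of projective spaces.
There is a problem of counting rational curves which meet general products
of linear subspaces that has non-real solutions however the real subspaces
are chosen.
The largest possible proportion of real solutions can be made arbitrarily
small, and the same holds for rational curves meeting Schubert varieties in
flag manifolds of type $A$.
\end{abstract}

\maketitle

\section*{Introduction}

Fulton raised the question of how many solutions to an enumerative problem
may be real~\cite{Fu}.
The problem is {\it fully real} if, for some general real choice of its
conditions, all of them are.
This is so for the 3264 conics tangent to five conics~\cite{RTV} and for
every Schubert problem on a Grassmannian~\cite{Va06,MTV}.
Sottile~\cite{So00} proved it for maps of any degree from $\PP^1$ to a
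Grassmannian satisfying simple Schubert conditions at prescribed points of
$\PP^1$.
His survey~\cite[\S3]{So03} recorded that no problem with conditions imposed
by general figures was known not to be fully real.
(Klein's theorem on the flexes of a plane curve does not involve conditions
of this kind.)

When the points of $\PP^1$ are not prescribed, one counts the rational curves
meeting given subvarieties, and the answer is a Gromov--Witten invariant.
Full reality is known for lines~\cite{So97} and for conics~\cite{BP} meeting
linear subspaces of $\PP^n$, and for rational plane cubics through 8
points~\cite{DK}.
Brugall\'e and Puignau~\cite{BP} discuss the general question.
We show that such a problem need not be fully real, even when the ambient
space is a product of projective spaces and the conditions are linear.

The positive results are proved by exhibiting one good configuration, often
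near a degenerate one.
A negative result must exclude every configuration.
We construct a problem whose solutions include approximate solutions to a
great many smaller problems, all having the same data.
We then use Ramsey's theorem to show that no data make all of the smaller
problems real at once.

\section{Statement of results}

Let $X=\PP^{n_1}\times\cdots\times\PP^{n_r}$ and let ${\mathcal M}_d$ be the
space of maps $f:\PP^1\to X$ of multidegree $d$.
A {\it linear subvariety} of $X$ is a product of linear subspaces of the
factors.
These are the Schubert varieties of $X$.
Fix the dimensions of the factors of linear subvarieties $L_1,\ldots,L_k$,
each of codimension at least 2, so that
$\sum_i(\operatorname{codim}L_i-1)=\dim{\mathcal M}_d-3$.
Our enumerative problem is the following.
\begin{equation}\label{eq:problem}
 \begin{minipage}{4.3in}
  Given general $L_1,\ldots,L_k$, how many rational curves of multidegree
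  $d$ in $X$ meet every $L_i$?
 \end{minipage}
\end{equation}
A solution is a tuple $(f,x_1,\ldots,x_k)\in{\mathcal M}_d\times(\PP^1)^k$
with $f(x_i)\in L_i$, taken up to reparameterization.
By Kleiman's theorem~\cite{Kl}, for $L_i$ in a Zariski open set there is a
constant finite number $\delta$ of solutions, each of multiplicity one, and
$\delta$ is a genus zero Gromov--Witten invariant of $X$~\cite{FP}.
We call $L_1,\ldots,L_k$ {\it general} if there are exactly $\delta$
solutions, each has multiplicity one, and they give $\delta$ distinct curves.
For the problems we construct, this holds on a dense Zariski open set.

\begin{thm}\label{thm:main}
There is a product $X$ of projective spaces and a
problem~\eqref{eq:problem} on $X$ such that, for every general choice of real
$L_1,\ldots,L_k$, some of the $\delta$ rational curves are not real.
\end{thm}

\begin{cor}\label{cor:flag}
For every $\epsilon>0$ there is a problem~\eqref{eq:problem} for which fewer
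than $\epsilon\delta$ of the curves are real, for every general real choice
of the $L_i$.
The same holds for a problem of counting rational curves which meet general
Schubert varieties in a partial flag manifold of type $A$.
\end{cor}

We give an explicit family of problems and prove that one of its members
satisfies Theorem~\ref{thm:main}.
The proof uses compactness, and gives no bound on the size of that member.

\section{A family of enumerative problems}

We specify a problem by listing the factors of $X$, the degree of the map to
each, and the conditions at the points $x_i$, which we call {\it marks}.
A mark is unconstrained in each factor where no condition is stated.
We use the same symbol for a mark and for its position in $\PP^1$.

\subsection*{The core}
Let $J\geq3$ be odd and $m\geq6$ be even.
Take $J$ disjoint {\it families} of $m$ marks.
For each family, take a factor $\PP^1$ of degree 2, and require the map to
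this factor to have a prescribed {\it value} $\eta(x)$ at each mark $x$ of
the family.
For each set of three marks from three different families, take one further
mark, its {\it anchor}, and a factor $\PP^1$ of degree 1 with prescribed
images for these four marks.
This prescribes their cross-ratio, a relation that we call a {\it tie}.

In all there are $n:=Jm+\binom{J}{3}m^3$ {\it core marks}, and $n$ is even.
The values and the cross-ratios are the $n$ {\it core data}.
A {\it configuration} is a placement of the core marks for which the required
maps exist.
The space $\cY$ of all choices of $J$ maps of degree 2 and $n$ positions,
distinct within each tie, is irreducible of dimension $n+5J$.
It maps to the space of core data, and the general fibre is the
$5J$-dimensional variety of configurations.

Any six marks of a family satisfy the {\it six-point relation}
\begin{equation}\label{eq:six}
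 \det\bigl(\,1,\ x_i,\ x_i^2,\ \eta_i,\ \eta_ix_i,\ \eta_ix_i^2\,
 \bigr)_{i=0,\ldots,5}\ =\ 0\,,\qquad\mbox{where }\eta_i=\eta(x_i)\,.
\end{equation}
We read this homogeneously, so that it is independent of the coordinates on
the source and the target.

A {\it subsystem} is a set $\Sigma$ of core marks which has at most six marks
from each family and which contains, with any anchor, the other three marks
of its tie.
Its {\it relations} are the ties of its anchors and the
relations~\eqref{eq:six} for those families with six marks in $\Sigma$.
Let $\Pi\subset\RR$ be a finite set, whose elements we call {\it pins}.
To {\it pin} a subsystem with $\rho$ relations is to place $|\Sigma|-\rho$ of
its marks at distinct pins.
A {\it solution} of the pinned subsystem is a placement of the other $\rho$
marks in $\PP^1(\CC)$ satisfying the relations, with the marks in each
relation distinct.
Real core data are {\it totally real} for $\Pi$ if the values in each family
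are distinct, no cross-ratio is $0$, $1$, or $\infty$, and every solution of
every pinned subsystem is real.

\subsection*{Relays}
Let $K\geq3$.
A {\it relay} is a factor $\PP^{K-1}$ of degree 1 in which a mark $x$ must
map to a given point $[v_0]$, and marks $q_0,q_1,\ldots,q_K$ must map to
given hyperplanes $\Lambda_a=0$.
Normalize so that $\Lambda_a(v_0)=1$.
These $K+1$ forms satisfy one linear relation $\sum\gamma_a\Lambda_a=0$, whose
coefficients are general subject to $\sum\gamma_a=0$.
A map $t\mapsto[v_0+(t-x)v]$ satisfies the conditions when
$\Lambda_a(v)=1/(x-q_a)$ for all $a$.
Writing $\tilde x$ for $q_0$, we see that the relay imposes the single
relation
\begin{equation}\label{eq:relay}
 \frac{\gamma_0}{x-\tilde x}\ +\ \sum_{a=1}^K\frac{\gamma_a}{x-q_a}\ =\ 0\,,
\end{equation}
with $x$ distinct from the other marks.
This says that the differential $\sum_a\gamma_a\,dt/(t-q_a)$ vanishes at $x$,
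so it has the same form in every coordinate $t$.
(It is a hyperplane in one of Kapranov's models of $M_{0,K+2}$~\cite{Ka}.)
We call $q_1,\ldots,q_K$ the {\it poles} of the relay.
Note that $\tilde x$ is a rational function of $x$ and the poles.

\subsection*{The problem}
Given $J,m,K$, and $D\geq1$, the problem $\cP_D$ has four parts.
\begin{enumerate}
\item[(i)]
 The core.
 Write $x_e=x_e^0$ for the position of the core mark $e$.
\item[(ii)]
 For each core mark $e$, three more marks $x_e^1,x_e^2,x_e^3$ and three
 relays, where the $i$th relay has $(x,\tilde x)=(x_e^{i-1},x_e^i)$.
 The $n$ first relays share one set of $K$ poles.
 Each of the other $2n$ relays has its own set of $K$ poles.
\item[(iii)]
 A map $g$ to $\PP^1$ of degree $(n-5J-1)/2$, with a prescribed value at each
 $x_e^3$.
\item[(iv)]
 Maps $z$ and $\varphi$ to $\PP^1$ of degrees 1 and $D$, both with prescribed
 values at $2D+1$ further marks.
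 We also prescribe the value of $\varphi$ at every pole.
\end{enumerate}
Take $z$ as the coordinate on the source.
The $2D+1$ marks in (iv) determine $\varphi$, and each pole may then be any
of the $D$ points in a fibre of $\varphi$.
Given a choice $q$ of all the poles, let $\cS(q)$ be the system of equations
(i)--(iii) for the remaining marks.
Its form does not depend on $D$.
Since $g$ has $n-5J$ parameters, (iii) imposes $5J$ conditions, and so
$\cP_D$ is a problem of the form~\eqref{eq:problem}.

\begin{lem}\label{lem:nonempty}
Suppose the $L_i$ in $\cP_D$ have algebraically independent coordinates.
Then they are general.
For every choice $q$, the poles are algebraically independent over the data
of {\rm(i)--(iii)}, and $\cS(q)$ has a solution.
\end{lem}

\noindent{\bf Proof. }
Every solution is a generic point of the irreducible variety of all tuples
$(f,x_i,L_i)$ with $f(x_i)\in L_i$.
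Each mark $x_i$ is constrained in at least two factors.
Reparameterizing one of these while fixing $x_i$ shows that
$f^{-1}(L_i)=\{x_i\}$ at the generic point.
As the curve determines its parameterization by $z$, distinct solutions give
distinct curves.
The poles are independent because their images under $\varphi$ are independent
over all other data.

It remains to find a transverse solution of $\cS(q)$ for some poles and some
data.
Choose the marks, the poles, and the maps in (i) and (iii) generally, and
choose general data which they satisfy.
Differentiating~\eqref{eq:relay} shows that the numbers
$\lambda_e:=dx_e^3/dx_e$ are general.
Thus the tuples $(x_e^3)$ allowed by (i) and (ii) have tangent space
$\operatorname{diag}(\lambda)V$, where $V$ is the tangent space to the variety of
configurations.
The tuples allowed by (iii) have a tangent space of complementary dimension.
Up to scaling the coordinates, it consists of the values at the $x_e^3$ of the
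polynomials of degree less than $n-5J$, so none of its Pl\"ucker coordinates
vanish.
By Laplace expansion, these two spaces are transverse for general $\lambda$.
\qed\bigskip

We will twice use the following result of Bukh and Matou\v{s}ek.

\begin{prop}[{\cite[\S2]{BM}}]\label{prop:BM}
For every $M$, each sufficiently large finite subset of $\,\PP^1_{\RR}$
contains $M$ points $t_1,\ldots,t_M$ which, in a suitable real projective
coordinate, satisfy $t_1\geq M$ and $t_{i+1}\geq t_i^M$.
\end{prop}

\section{Proof of Theorem~\ref{thm:main}}

An {\it $N$-set} of pins consists of the point $0$, together with $N$ points
within $1/N$ of $-1$ and $N$ points within $1/N$ of $1$.
We deduce Theorem~\ref{thm:main} from two results, which are proved in the
next two sections.

\begin{thm}\label{thm:pin}
Given $J,m$, and $N$, there is a $K$ with the following property.
If $\cP_D$ is fully real for every $D$, then some core data are totally real
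for some $N$-set of pins.
\end{thm}

\begin{thm}\label{thm:core}
There exist $J,m$, and $N$ such that no core data are totally real for any
$N$-set of pins.
\end{thm}

\noindent{\bf Proof of Theorem~\ref{thm:main}. }
Take $J,m,N$ from Theorem~\ref{thm:core} and then $K$ from
Theorem~\ref{thm:pin}.
For some $D$, the problem $\cP_D$ is not fully real.
\qed\bigskip

\noindent{\bf Proof of Corollary~\ref{cor:flag}. }
Take $j$ copies of this problem which share the factor $z$ and nothing else.
The resulting problem has $\delta^j$ solutions, and at most $(\delta-2)^j$ of
them are real.
This proves the first statement.

Given a problem~\eqref{eq:problem}, consider the manifold of flags
$$
 0=E_0\subset H_1\subset E_1\subset H_2\subset\cdots\subset H_r\subset E_r
$$
in a fixed space $E_r$, where $\dim H_i/E_{i-1}=1$ and
$\dim E_i/E_{i-1}=n_i+1$.
It fibres over the manifold of flags $E_\bullet$, with fibre $X$.
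Its Schubert cells correspond to pairs consisting of a cell in the base and a
cell in the fibre.
Pair the cell of $L_1$ with the point of the base, and the cell of each other
$L_i$ with the dense cell of the base.
A curve in the class $d$ of the fibre lies in a fibre, and the first condition
determines which.
General Schubert varieties of these types meet that fibre in general linear
subvarieties $L_1,\ldots,L_k$, which are real when the defining flags are.
The two problems thus have the same complex and real solutions.
\qed

\section{Proof of Theorem~\ref{thm:pin}}

The idea is that a relay can hold $x$ near one of its poles while leaving
$\tilde x$ free.
Some solutions of $\cP_D$ therefore have any $5J$ chosen core marks near any
$5J$ chosen poles.

Set $\ell:=2N+1+5J$, choose an integer $\beta>(16n\ell)^2$, and set
$K:=8(n\beta+\ell)$.
Suppose that every $\cP_D$ is fully real.
Having only real solutions is an open condition on general real data, so for
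each $D$ we may fix such data with algebraically independent coordinates.
By Lemma~\ref{lem:nonempty}, every choice $q$ of the poles is real, and so is
every solution of $\cS(q)$.

\subsection*{Placing the poles}
Consider one of the $2n+1$ sets of poles.
Choose eight disjoint closed arcs of $\PP^1_\RR$, each containing the values
of $\varphi$ at $K/8$ of these poles.
Over one of these arcs, $I$, the total ramification of $\varphi$ is at most
$(2D-2)/8$.
Call the poles with values in $I$ {\it mobile}.
A component of $\varphi^{-1}(I)$ of degree $j\geq2$ over $I$ has ramification
at least $j-1\geq j/2$, so at least $D/2$ components map bijectively to $I$.
Each of them contains a real point, and so is stable under conjugation and
lies in $\PP^1_\RR$.
We obtain at least $D/2$ disjoint real arcs, and each mobile pole may be placed
in any one of them.

Let $\bR$ be a non-principal ultrapower of $\RR$ indexed by $D$, and set
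$\bC:=\bR(\sqrt{-1})$.
Let $v$ be the valuation on $\bC$ whose ring consists of the elements of
finite absolute value.
The data of (i)--(iii) become algebraically independent elements of $\bR$.
A choice of the poles for every $D$ gives poles $q$ over $\bR$, algebraically
independent over these data, and by {\L}o\'s's theorem,
\begin{equation}\label{eq:allreal}
 \mbox{every solution of $\cS(q)$ over $\bC$ is real.}
\end{equation}

Apply Proposition~\ref{prop:BM} to one point from each arc, with $M$ tending to
infinity with $D$.
Discard the first and last of the selected arcs, and keep every third of the
others.
For each set of poles, this gives a real coordinate $t$ and an ordered
collection of arcs, indexed by an infinite interval of nonstandard integers,
such that $t$ is positive on each arc and is infinitely larger on any later
arc.
We identify the poles of this set with their $t$-coordinates.

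Fix the poles that are not mobile arbitrarily.
Passing to an infinite subinterval, we may assume that each of these is, in
absolute value, either infinitely smaller or infinitely larger than all the
arcs.
For each relay using this set of poles, set aside the $\beta$ mobile poles
with the largest $|\gamma_a|$.
From those that remain, choose an ordered list of {\it active} poles, $\ell$
of them for the shared set and one for each other set.
The active poles will lie in distinct intermediate arcs, in this order.
We place every other mobile pole in the first or the last arc so that
\begin{equation}\label{eq:LO}
 \Bigl|\,\theta\gamma_0+\sum_{b\geq1,\ |q_b|<q_a}\gamma_b\,\Bigr|\ \geq\
 4|\gamma_a|
\end{equation}
for every relay using this set, every active pole $q_a$, and
$\theta\in\{0,1\}$.
To see that this is possible, place them by tossing fair coins.
Erd\H{o}s's form of the Littlewood--Offord lemma~\cite{Er} states that, given
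$\beta$ real numbers of absolute value at least 1, at most
$\binom{\beta}{\lfloor\beta/2\rfloor}\leq2^\beta/\sqrt\beta$ of their subset
sums lie in any half-open interval of length 1.
Hence each of the at most $2n\ell$ inequalities~\eqref{eq:LO} fails with
probability at most $8/\sqrt\beta$, and some placement satisfies them all.

Let $F\subset\bR$ be the field generated by the data of (i)--(iii), the poles
that are not active, and the coefficients relating the coordinates $t$ to $z$.
It is countable, while an infinite interval of nonstandard integers is not.
We may therefore place the active poles one after another so that their
valuations, each taken in its own coordinate $t$, are linearly independent
over $\QQ$ modulo $\QQ\,v(F^\times)$.

Suppose that elements of $\bC$ have valuations independent in this sense.
Then any non-zero polynomial in them over $F$ has a unique term of least
valuation.
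It follows that they are algebraically independent over $F$, and that the
valuation of any non-zero element algebraic over the field they generate over $F$ is a
rational combination of theirs and of $v(F^\times)$.
For an active pole $q_a$, set
$$
 \Delta(q_a)\ :=\ \{t\in\bC\ :\ |t-q_a|\leq q_a/2\}\,.
$$
The valuation is constant on this disc.
Thus these remarks still apply if we replace active poles by arbitrary points
of their discs.

\begin{lem}\label{lem:root}
Let $q_a$ be an active pole of a relay.
Suppose that $\tilde x$ and the other poles of the relay are defined over an
algebraically closed field $E$, with $F\subset E\subset\bC$ and
$v(q_a)\notin v(E^\times)$.
Then~\eqref{eq:relay} has exactly one root $x$ in $\Delta(q_a)$.
It is simple and lies in the interior.
\end{lem}

\noindent{\bf Proof. }
Write~\eqref{eq:relay} as $G(x)+\gamma_a/(x-q_a)=0$, omitting any term whose
pole is at $\infty$.
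The rational function $G$ is defined over $E$, so none of its zeroes or poles
has the valuation of $q_a$.
By~\eqref{eq:LO}, its residues inside the circle $|x|=q_a$ have a sum of
absolute value at least $4|\gamma_a|$.
On the annulus $q_a/2\leq|x|\leq3q_a/2$, the function $G$ is a monomial times a
factor infinitely close to 1.
Cauchy's inequality then gives $|xG(x)|>3|\gamma_a|$ throughout the annulus.
On the boundary of $\Delta(q_a)$ we have $|x-q_a|\geq|x|/3$, and so
$|(x-q_a)G(x)|>|\gamma_a|$.
Now apply Rouch\'e's theorem to $(x-q_a)G(x)+\gamma_a$.
For rational functions of a given degree, the theorems of Cauchy and Rouch\'e
are first-order statements, and so they hold over $\bR$.
\qed

\subsection*{A fixed point}
We will also use that a finite unramified semialgebraic covering of a
polydisc is trivial, and that a continuous semialgebraic map from a closed
polydisc to itself has a fixed point.
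These hold over $\bR$ by the Tarski--Seidenberg principle~\cite{BCR}.
\medskip

\noindent{\bf Claim:}
{\it Let $S$ be a set of $5J$ core marks, and let $a_e$, for $e\in S$, be
distinct active poles of the shared set.
Then every configuration with $x_e=a_e$ for all $e\in S$ is real.}
\medskip

Fix such a configuration.
The map from $\cY$ which records the core data and the positions of $S$ is
defined over $\QQ$.
Its source and target have the same dimension and its image contains a generic
point, so it is finite and unramified over every generic point.
Hence the configurations form a trivial covering of the polydisc
$A:=\prod_{e\in S}\Delta(a_e)$.
We follow the sheet through the given configuration.

For $e\in S$, let $b_e$ and $c_e$ be the active poles of the second and third
relays of $e$.
Let $F_1$ be generated over $F$ by all the other active poles.
We define a map $\Phi$ from $B:=\prod_{e\in S}\Delta(b_e)$ to itself.
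Given $u\in B$, set $x_e^1:=u_e$ for $e\in S$, and proceed as follows.

First, Lemma~\ref{lem:root} applies to the first relay of $e$ and its pole
$a_e$, with $E$ the algebraic closure of the field generated by $F$, $u_e$, and
the other shared poles.
This gives $x_e\in\Delta(a_e)$ for $e\in S$, and our sheet gives the remaining
core marks.
As $u_e$ is a rational function of $x_e$ over $F_1$, the $x_e$ with $e\in S$
are algebraically independent over $F_1$.
So these $x_e$, the data of (i)--(iii), and all poles other than the $b_e$ and
$c_e$ are algebraically independent over $\QQ$.

Next, for $e\notin S$, the three relays determine $x_e^1,x_e^2,x_e^3$
rationally from $x_e$.
Each step involves the independent coefficients of a new relay.
Thus no denominator vanishes, and these $n-5J$ points $x_e^3$ are
algebraically independent over the values prescribed for $g$.
They determine $g$, which is unramified over its remaining $5J$ prescribed
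values.
Since this is so for every $u\in B$, we may choose $x_e^3$, for $e\in S$, in the
required fibre of $g$, continuously in $u$.

Finally, these $x_e^3$ are algebraic over $F_1(u)$.
So Lemma~\ref{lem:root} applies to the third relay of $e\in S$ and gives
$x_e^2\in\Delta(c_e)$.
It then applies to the second relay, with $E$ the algebraic closure of
$F(x_e^2)$, and gives a point $\Phi_e(u)\in\Delta(b_e)$.

The map $\Phi$ is continuous and semialgebraic.
At a fixed point all equations of $\cS(q)$ hold, so by~\eqref{eq:allreal} our
sheet has a real point, lying over a real point of $A$.
The sheet and its conjugate agree there, and hence on all of $A$.
This proves the claim.

\subsection*{Subsystems}
Let $\Pi$ consist of the first $2N+1$ active shared poles, and consider a
solution over $\bC$ of a pinned subsystem $\Sigma$.
Add marks to $\Sigma$, pinned at the other $5J$ active shared poles, until each
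family has five or six marks in $\Sigma$.
Exactly $5J$ marks are now pinned.

There are $|\Sigma|$ core data belonging to $\Sigma$, namely the values of its
marks and the cross-ratios of its ties.
Consider the variety of all positions and data for $\Sigma$ which satisfy the
relations, with the marks in each relation distinct.
For fixed positions, each relation is a non-trivial equation in its own data,
so this variety has dimension $|\Sigma|+5J$.
The data and the pins are algebraically independent, so our solution lies in no
subvariety of smaller dimension defined over $\QQ$.
In particular, all its marks are distinct, and the values in each family are
taken by a map of degree exactly 2.
(If~\eqref{eq:six} holds and there is no such map, then a map of degree 1 takes
five of the values or a constant takes four, which imposes at least two
conditions.)

Place the remaining marks of each family in the required fibres of these maps.
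Their values are independent of everything chosen so far, so all these marks
are distinct, and the remaining ties determine their anchors.
The result is a configuration, which is real by the claim.
Thus the core data are totally real for $\Pi$, over $\bR$.

If $a$ is the middle element of $\Pi$, then $\Pi$ is an $N$-set in the coordinate
$(t-a)/(t+a)$.
The existence of totally real core data and an $N$-set is a first-order
statement, so it holds over $\RR$.
\qed

\section{Proof of Theorem~\ref{thm:core}}

Suppose that totally real data exist for all $J,m$, and $N$.
We will find a pinned subsystem with a non-real solution.
Its source is the following degeneration.
When three of the six values in~\eqref{eq:six} cluster, three of the marks may
cluster at a ramification point, and the size of their cluster is then a square
root.
Such roots are familiar from degeneration formulas~\cite{Va00} and from edges of
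even weight in real tropical geometry~\cite{Mi}.
Our task is to hold the shape of the cluster fixed using the other relations,
whose data may be arbitrarily degenerate.

\subsection*{Normalizing the data}
Write the tie of marks $x,w,w'$ with anchor $p$ as
\begin{equation}\label{eq:tie}
 \frac{(x-w)(w'-p)}{(w'-w)(x-p)}\ =\ \tau\,,
 \qquad\mbox{or}\qquad
 \frac{x-w'}{x-p}\ =\ (1-\tau)\,\frac{w-w'}{w-p}\,.
\end{equation}
The ratios $|\tau|:1:|1-\tau|$ are attached to the pairs $\{x,w\}$, $\{w,w'\}$,
$\{x,w'\}$ in a way that does not depend on the order of the three marks.
Choose a pair with the smallest of these, and call it the {\it close pair}.
If it is $\{x,w\}$, then $-1\leq\tau\leq1/2$.
In that case $x$ is the image of $w$ under the M\"obius map with fixed points
$w'$ and $p$ and multiplier $1-\tau\in[1/2,2]$.

Let $M$ be an integer, and take $N=M$ and $J,m$ sufficiently large.
By the product Ramsey theorem~\cite{GRS}, we may shrink the families so that
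which two of three given families contain the close pair of a tie does not depend
on the marks.
By Ramsey's theorem, we may pass to a long ordered list of families in which
these are always the first and second, always the first and third, or always the
second and third.
Reversing the list turns the last case into the first.
Take the first three families, and one mark $w_i$ from each of the others,
numbered forwards in the first case and backwards in the second.
Then, whenever $x$ is in one of the three families and $i<j$, the tie
$(x,w_i,w_j)$ has close pair $\{x,w_i\}$.
Let $\tau(x,i,j)$ be its constant in~\eqref{eq:tie}.

By Proposition~\ref{prop:BM}, each of the three families has 31 marks whose
values, in a suitable coordinate, satisfy $\eta^{(1)}\geq M$ and
$\eta^{(i+1)}\geq(\eta^{(i)})^M$.
Name the families $Y,Y',Y''$, where $Y$ has the largest $\eta^{(12)}$.
Call the first 12 of these marks in each family {\it low}.
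Let $x_0$ be the 13th mark of $Y$ and $T$ its value, and call the last 18 marks of
$Y$ {\it high}.
Applying Ramsey's theorem again, we keep $M$ of the $w_i$ so that, for each of
these 55 marks $x$, the integer
$$
 \min\left\{M,\ \left\lfloor
 \frac{-M\log|\tau(x,i,j)|}{\log T}\right\rfloor\right\}
$$
is independent of $i<j$.

Now let $\bR$ be a non-principal ultrapower of $\RR$ indexed by $M$, and set
$\bC:=\bR(\sqrt{-1})$.
We have marks $w_1,w_2,\ldots$, the pin $0$, and infinitely many pins infinitely
close to each of $-1$ and $1$, which we call the two {\it sides}.
Every solution over $\bC$ of a pinned subsystem is real.
The element $T$ is infinite, and
$$
 \cO\ :=\ \{c\in\bC\ :\ |c|^j\leq T\mbox{ for }j=1,2,\ldots\}
$$
is a valuation ring.
Its maximal ideal $\fm$ consists of those $c$ with $|c|^j\leq1/T$ for some $j$.
The residues of real elements form an ordered field $\Bbbk$, and
$\cO/\fm=\Bbbk(\sqrt{-1})$.
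We write $\equiv$ for congruence modulo $\fm$.

The low values of each family lie in $\cO$ and have distinct residues, and the
high values exceed every power of $T$.
Each of our 55 marks $x$ is of one of two kinds.
It is {\it loose} if every $\tau(x,i,j)$ is a unit of $\cO$.
Otherwise it is {\it tight}: there is a rational $c>0$ with
$|\tau(x,i,j)|\leq T^{-c}$ for all $i<j$.

\begin{lem}\label{lem:elliptic}
Among any $17$ loose high marks there are three for which, for some $i<j$, the
constants $\tau(x,i,j)$ have distinct residues.
\end{lem}

\noindent{\bf Proof. }
If not, then two of them, $x$ and $x'$, have $\tau(x,i,j)\equiv\tau(x',i,j)$ for
each of the four pairs $(1,2)$, $(1,3)$, $(4,5)$, $(4,6)$.
Let $\mu_{ij}$ be the larger of $1-\tau(x,i,j)$ and its inverse.
Then $1<\mu_{ij}\leq2$ and $\mu_{ij}-1$ is a unit.
By symmetry, assume that $\mu:=\mu_{12}$ is the largest of the four.
Consider the subsystem with the ties
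$$
 (x,w_1,w_2),\quad(x',w_1,w_2),\quad(x',w_4,w_5),\quad(x,w_4,w_6)\,.
$$
Pin $w_2$ at $0$, and pin $w_5$, $w_6$, and the anchors on the sides.
The ties give real M\"obius maps $x\mapsto w_1\mapsto x'\mapsto w_4\mapsto x$.
We will make their composition elliptic.
Its fixed points then give non-real solutions, which is a contradiction.

Invert the coordinate, so that $w_2=\infty$ and the sides remain at $\pm1$.
Replace the constants of $x'$ by those of $x$, which changes the matrices below
only modulo $\fm$.
Write $o(1)$ for an infinitesimal of $\bR$.
If $p,p'$ are the first two anchors and $\lambda:=1-\tau(x,1,2)$, then $x'=x+b$,
where $b=(p'-p)(1-1/\lambda)$.
Put $p$ and $p'$ on opposite sides so that $b<0$.
Then
$$
 \frac{2(\mu-1)}{\mu}\,(1+o(1))\ \leq\ -b\ \leq\ 2+o(1)\,.
$$

For each of the last two maps, put its attracting fixed point near $1$ and its
repelling fixed point near $-1$.
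Their matrices are $C_j+S_jZ_j$ for $j=5,6$, where
$C_j\pm S_j=\mu_{4j}^{\pm1/2}$ and $Z_j$ is traceless and infinitely close to
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
Define $C$ and $S$ by $C\pm S=(\mu_{45}\mu_{46})^{\pm1/2}$.
Since $S_5S_6$ is at most $C-1$ and at most $S$, the product of these two matrices
has trace $2+2(C-1)(1+o(1))$ and lower left entry $S(1+o(1))$.
The whole composition thus has determinant 1 and trace
$$
 2\ +\ S\left(\frac{2(C-1)}{S}\,(1+o(1))\ +\ b\,(1+o(1))\right).
$$
Here $S$ is a unit with $0<S\leq3/4$, and $(C-1)/S\leq(\mu-1)/(\mu+1)$.
The trace therefore exceeds $1/3$ and is less than 2 by a unit.
So the composition is elliptic, and it remains so after a real perturbation in $\fm$.
\qed

\subsection*{Attaching marks}
Tight marks allow us to force several marks to nearly coincide.
Solving~\eqref{eq:tie} for $w$ and for $x$ gives
\begin{equation}\label{eq:solve}
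 w-x=\frac{-\tau(w'-x)(x-p)}{(w'-p)-\tau(x-p)}\,,\qquad
 x-w=\frac{\tau(w'-w)(w-p)}{(w'-p)-\tau(w'-w)}\,.
\end{equation}
Let $h$ be tight.
A {\it site} with {\it head} $h$ consists of new marks $w_{i_1},\ldots,w_{i_r}$,
where $i_1<\cdots<i_r$, and the ties $(h,w_{i_j},w_{i_{j+1}})$ for $j<r$.
We pin $w_{i_r}$ and all the anchors on the sides, with $w_{i_r}$ and the last
anchor on opposite sides.
To {\it attach} another of our 55 marks $x$, we add the tie $(x,w_{i_1},w_{i_2})$
and pin its anchor on a side.
Each tie added in this way comes with one new unpinned mark.

Suppose that $h\in\cO$ is not congruent to any of these pins.
Then~\eqref{eq:solve} determines $w_{i_{r-1}},\ldots,w_{i_1}$ and the attached
marks in turn, as rational functions of $h$, and every denominator is a unit.
The difference $w_{i_j}-h$ gains a factor $\tau$ at each step.
We take $r$ so large that $w_{i_1}$, $w_{i_2}$, and hence all attached marks, lie
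in $h+T^{-1}\cO$.

\subsection*{Two limits of the six-point relation}
Set $\varepsilon:=T^{-1/2}$.
Suppose that six marks of a family are at
$\varepsilon\xi_0,\varepsilon\xi_1,\varepsilon\xi_2$ and $1/s_3,1/s_4,1/s_5$, with
$\xi_i,s_i\in\cO$.
Call the first three {\it inner} and the others {\it outer}.
In~\eqref{eq:six}, multiply the outer rows by $s_i^2$.

Suppose first that all six marks are low.
Expanding along the inner rows and dividing by $\varepsilon$, the relation becomes
\begin{equation}\label{eq:low}
 [1,\eta,\xi\eta]\,[1,\eta,s]\ -\ [1,\eta,\xi]\,[1,\eta,s\eta]\ \equiv\ 0\,,
\end{equation}
where the brackets are $3\times3$ determinants formed from the inner or the outer
marks.
This says that $\nu_{\rm in}=\nu_{\rm out}$, where these are the residues of
$[1,\eta,\xi\eta]/[1,\eta,\xi]$ and $[1,\eta,s\eta]/[1,\eta,s]$ in the projective
line.
If the $\xi_i$ have distinct residues, then $\nu_{\rm in}$ is the image of $\infty$
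under the M\"obius map $\xi_i\mapsto\eta_i$ over $\cO/\fm$, and likewise for
$\nu_{\rm out}$.
If $s_3\equiv s_4\not\equiv s_5$, then $\nu_{\rm out}$ is still defined, and is the
residue of $\eta_5$.

Suppose instead that the inner marks are $x_0$ and two high marks $x_1,x_2$, and
that the outer marks are low marks of $Y$ whose $s_i$ have distinct residues.
Divide the rows of $x_1$ and $x_2$ by their values.
Their first three entries become smaller than every power of $\varepsilon$, and may be
ignored.
In the last three columns, pass to the basis $1,\ x-x_1,\ (x-x_1)(x-x_2)$.
The determinant is then $\pm\varepsilon(\xi_1-\xi_2)$ times a $4\times4$ determinant
whose rows are congruent to
$$
 \bigl(1,\ 0,\ 0,\ (\xi_0-\xi_1)(\xi_0-\xi_2)\bigr)
 \qquad\mbox{and}\qquad(s_i^2,\ s_i,\ 1,\ \eta_i),\quad i=3,4,5\,.
$$
After dividing by $\varepsilon$ and a unit, the relation becomes
\begin{equation}\label{eq:high}
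 (\xi_1-\xi_2)\bigl((\xi_0-\xi_1)(\xi_0-\xi_2)-\kappa\bigr)\ \equiv\ 0\,,
\end{equation}
where $\kappa$ is the coefficient of $s^2$ in the quadratic polynomial taking the value
$\eta_i$ at $s_i$ for $i=3,4,5$.

\subsection*{Fixing the shape of the inner marks}
We give three ways to arrange that $x_0$ and two high marks $x_1,x_2$ are at
$\varepsilon\xi_0,\varepsilon\xi_1,\varepsilon\xi_2$, with
\begin{equation}\label{eq:shape}
 \xi_i\ \equiv\ \sigma_iu\,,\qquad\mbox{where }
 \sigma_0,\sigma_1,\sigma_2\in\Bbbk\mbox{ are distinct}
\end{equation}
and $u$ is an unknown.
All anchors are pinned on the sides.
\smallskip

(A) Suppose that at least 17 high marks are loose.
By Lemma~\ref{lem:elliptic} we may choose $x_1$, $x_2$, and $i<j$ so that the
constants $\tau(x,i,j)$ of $x_0,x_1,x_2$ have distinct residues.
Impose these three ties, pin $w_i$ at $0$, and set $w_j=\varepsilon u$.
By~\eqref{eq:solve}, we obtain~\eqref{eq:shape} with $\sigma_0,\sigma_1,\sigma_2$ these residues.
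\smallskip

(B) Suppose that $x_1,x_2$ are tight and $x_0$ is loose.
Form sites with heads $x_1$, pinned at $0$, and $x_2=\varepsilon u$.
Let their first marks be $w_i$ and $w_j$, chosen with $i<j$, and impose the tie
$(x_0,w_i,w_j)$.
Then~\eqref{eq:shape} holds with
$(\sigma_0,\sigma_1,\sigma_2)\equiv(\tau(x_0,i,j),0,1)$.
\smallskip

(C) Suppose we have three sites whose heads are not in $Y'$, containing $x_0,x_1,x_2$
respectively, either as heads or as attached marks.
Pin the first head at $0$ and put the others at $\varepsilon u$ and $\varepsilon u'$,
where $u'$ is a second unknown.
Pin three low marks of $Y'$, two on one side and one on the other.
These determine $\nu_{\rm out}$.
Attach to the three sites three further low marks of $Y'$ whose values do not have
residue $\nu_{\rm out}$.
The relation~\eqref{eq:low} for $Y'$ is a non-zero constant multiple of
$u'-\sigma u\equiv0$, where $\sigma$ is a cross-ratio of four distinct points of
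$\PP^1(\Bbbk)$.
This gives~\eqref{eq:shape} with $(\sigma_0,\sigma_1,\sigma_2)=(0,1,\sigma)$.

\subsection*{Fixing the outer marks}
Reserve pins $1/s_4$ and $1/s_5$ on opposite sides, and let $x_3$ be the third low mark
of $Y$.
We arrange, along with~\eqref{eq:shape}, that $x_3=1/s_3$, where the residue of $s_3$
is a constant in $\Bbbk$ different from the residues of $s_4$ and $s_5$.
\smallskip

{\it Case 1. Some low mark $h$ of $\,Y''$ is loose.}
If (A) does not apply, then two high marks are tight.
We then use (B) if $x_0$ is loose, and (C) with heads $x_0,x_1,x_2$ if it is tight.
In each case, some $w_i$ has a real position in $\fm$ which does not depend on the
unknowns.
With new indices $i<i_1<i_2<i_3<i_4$, impose the ties
$$
 (h,w_i,w_{i_1}),\quad(h,w_{i_2},w_{i_3}),\quad(x_3,w_{i_2},w_{i_4})\,.
$$
In each, pin the third mark and the anchor on opposite sides.
The ties give M\"obius maps $w_i\mapsto h\mapsto w_{i_2}\mapsto x_3$, and we choose the
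sides so that each has its attracting fixed point near $1$.
All three then move our point to the right.
The first moves it by a unit, as $h$ is loose.
The multipliers lie in $[1/2,2]$, so $x_3$ is a positive unit which is at most
$7/9+o(1)$.
Thus $s_3$ is as required.
\smallskip

{\it Case 2. Every low mark of $\,Y''$ is tight.}
Use (C), with three low marks of $Y''$ as the heads and with $x_0,x_1,x_2$ attached.
When $u'\equiv\sigma u\not\equiv0$, these heads determine a point
$\nu_{\rm in}\in\PP^1(\Bbbk)$ for $Y''$ which is independent of $u$.
Pin two more low marks of $Y''$ on opposite sides, and put a sixth, $h$, at $1/s$, where
$s$ is a third unknown.
Choose these three so that their values do not have residue $\nu_{\rm in}$.
The relation~\eqref{eq:low} for $Y''$ then becomes a non-zero constant multiple of
$u(s-\bar s)\equiv0$, where $\bar s\in\Bbbk$ is the image of the residue of $\eta(h)$
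under a fixed M\"obius map.

Reserve two more pins on opposite sides.
At least six marks are available for $h$, and they give different $\bar s$.
We may therefore assume that $\bar s\neq0$ and that $1/\bar s$ is not the residue of any
of the four reserved pins.
Form a site with head $h$, using the two new pins for its last mark and last anchor, and
attach $x_3$.
Pin the other anchors on a side where no pin has residue $1/\bar s$.
Then $s_3\equiv s\equiv\bar s$, as required.

\subsection*{The non-real solution}
Pin two more low marks of $Y$ at $1/s_4$ and $1/s_5$.
The residues of $s_3,s_4,s_5$ are distinct elements of the ordered field $\Bbbk$.
There are at least two low values of $Y$ on either side of $\eta(x_3)$.
So we may choose these two marks to make the value at the middle residue either the
largest or the smallest of the three.
The residue of $\kappa$ is negative in the first case and positive in the second.
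Make the choice for which it has the sign opposite to
$(\sigma_0-\sigma_1)(\sigma_0-\sigma_2)$.

We have built a pinned subsystem.
Its ties express all its unpinned marks as rational functions of the unknowns, which are
$u$ and possibly $u'$ and $s$.
There remains one six-point relation for each unknown, coming from $Y$, $Y'$, and $Y''$,
respectively.
By~\eqref{eq:high} and~\eqref{eq:shape}, their reductions modulo $\fm$ have the solution
$$
 u^2\ =\ \frac{\kappa}{(\sigma_0-\sigma_1)(\sigma_0-\sigma_2)}\ <\ 0\,,
 \qquad u'=\sigma u\,,\qquad s=\bar s\,.
$$
Solving for $u'$, $s$, and $u$ in this order shows that it is a simple solution, and all
our denominators are units there.
A valuation ring of an algebraically closed field is henselian, so it lifts to a solution
over $\cO$, in which $u$ is not real.

The marks in each six-point relation are distinct: the inner marks lie in $\fm$ and have
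distinct residues $\xi_i$, while the outer marks are units which are distinct pins or have
distinct residues.
Each tie determined one mark from three distinct ones, so its four marks are distinct.
We have found a solution of a pinned subsystem with a mark at the non-real point
$\varepsilon u$.
This contradicts total reality.
\qed

\section{Further Remarks}

The freedom of the marks is essential in Theorem~\ref{thm:main}.
If their positions are prescribed, as in~\cite{So00}, then the conditions on each factor
of $X$ are linear and independent of the other factors, so an isolated solution is
unique and real.
Free marks let many factors constrain the same unknowns.
Systems of this kind for maps of degree 1 have been studied over $\CC$ as cross-ratio
degrees and Kapranov degrees~\cite{Si,BELL}.

The only place where the degree $D$ enters is in placing the poles.
One might try to make $\cP_D$ real by gathering the $D$ choices for each pole into a tiny
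cluster of their own, so that the systems $\cS(q)$ all nearly coincide.
The Riemann--Hurwitz formula prevents this, as it forces many totally real fibres of
$\varphi$ to interlace.
\medskip

Our examples have many factors and large degree.
By the Tarski--Seidenberg theorem, full reality of a given problem is decidable, so a
search through the problems $\cP_D$ would in principle find one.
We do not know a small example.
\medskip

We end with the cases that this method does not reach.
It does not decide whether the rational plane curves of degree $d$ through $3d-1$ points
may all be real for every $d$, nor the same question for a single projective space or
Grassmannian.
Nor does it decide whether every classical Schubert problem on a flag manifold of type $A$
is fully real.
Corollary~\ref{cor:flag} shows that a positive answer to any of these cannot extend to all
genus zero Gromov--Witten invariants of flag manifolds.

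\end{document}
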